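\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sing}{Sing}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}

\title[Singular limits of compact K\"ahler manifolds with $c_1=0$]
{Singular limits of compact K\"ahler manifolds\\ with vanishing first Chern class}
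\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a proper flat family with connected fibers over a connected complex
manifold, one fiber of which is a compact K\"ahler manifold with vanishing real
first Chern class. We show that every fiber with log terminal singularities is
bimeromorphic to a compact K\"ahler manifold. Nothing is assumed about the total
space. In a hyperk\"ahler family, every fiber with rational singularities is
bimeromorphic to a hyperk\"ahler manifold.
\end{abstract}

\maketitle

\section{Introduction}

Let $\pi\colon\cX\to\Delta$ be a proper flat morphism onto a disc whose fibers
$X_t$ over $\Delta^*=\Delta\setminus\{0\}$ are K\"ahler manifolds. By Hironaka's
example \cite{Hir62}, the central fiber $X_0$ can fail to be K\"ahler even when
it is smooth. When it is singular, it need not even be bimeromorphic to a
K\"ahler manifold. Indeed, contracting the two cycles of rational curves on a
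suitable hyperbolic Inoue surface gives a normal surface with two cusps which
deforms to K3 surfaces \cite[Chapter III]{Loo81}, and its resolution has $b_1=1$.

An irreducible compact complex space is in \emph{Fujiki's class $\cC$} if it is
bimeromorphic to a compact K\"ahler manifold. Subvarieties, meromorphic images
and generically finite covers of spaces in $\cC$ are again in $\cC$
\cite{Fuj78,Var89}. Cusps are log canonical but not rational. Koll\'ar
\cite{Kol22} conjectured that a limit of Moishezon varieties with rational
singularities is Moishezon, and the K\"ahler counterpart reads as follows.

\begin{conjecture}\label{conj}
If $X_t$ is a K\"ahler manifold for $t\ne0$ and $X_0$ has rational singularities,
then $X_0$ is in Fujiki's class $\cC$.
\end{conjecture}

For smooth $X_0$ this is a classical question; see \cite[\S5]{DP04}, and
\cite{Pop13} for projective fibers. Li \cite{Li1} answered it when $X_0$ is
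smooth and $c_1(X_t)=0$, and showed in \cite{Li2} that such a limit can be
non-K\"ahler in every dimension at least four. Liu and Shen \cite{LS2} then
extended his theorem to smooth families over any connected base having a single
K\"ahler fiber with $c_1=0$.

For singular limits, Koll\'ar, Laza, Sacc\`a and Voisin \cite{KLSV} proved that
a \emph{projective} degeneration of hyperk\"ahler manifolds whose central fiber
has a non-uniruled component is birational to a smooth family after a finite
base change. The polarization on the total space is essential to their argument.

In this paper we allow singular fibers and assume no positivity on the total
space.

\begin{theorem}\label{thm:main}
Let $\pi\colon\cX\to B$ be a proper flat morphism with connected fibers onto a
connected complex manifold. Suppose that one fiber $X_b$ is a K\"ahler manifold
with $c_1(X_b)=0$ in $H^2(X_b,\R)$. Then every fiber with log terminal
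singularities is in Fujiki's class $\cC$. If $K_{X_b}$ is trivial, the same holds
for every fiber with rational singularities.
\end{theorem}

\begin{theorem}\label{thm:hk}
If moreover $X_b$ is an irreducible hyperk\"ahler manifold, then every fiber with
rational singularities is bimeromorphic to an irreducible hyperk\"ahler manifold
deformation equivalent to $X_b$.
\end{theorem}

Theorem~\ref{thm:main} establishes Conjecture~\ref{conj} for manifolds with
trivial canonical bundle. The example above shows that ``log terminal'' cannot be
weakened to ``log canonical''. We do not prove the conjecture for arbitrary
K\"ahler fibers, although the results of Section~\ref{sec:mass} hold in that
generality.

Let us outline the proof. Three tools of the smooth case are missing: Ehresmann's
theorem, a smooth family of Gauduchon metrics, and foliations with compact leaves
on $X_0$.

First, we replace Ehresmann's theorem in degrees one and two. Perversity of nearby
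cycles reduces the finiteness of the monodromy to a statement about rational
surface singularities. The invariant classes then extend to a resolution of $\cX$.

Then we bound the masses of positive currents near the regular part of $X_0$. We
start from the representatives with poles in $t$ used in
\cite[Proposition 3.3]{Li1}. Li removes the pole from a Gauduchon integral by
letting the argument of $t$ vary, a device credited in \cite{LS2} to Rao and Li.
We apply the same idea to the forms themselves, with the pseudoconcavity of the
regular part of $X_0$ in place of a Gauduchon metric.

Finally, we pass to the limit in the projections onto the Beauville--Bogomolov
factors, without trying to split $X_0$. For hyperk\"ahler factors we adapt the
Torelli argument of \cite{Li1,LS1}, and for strict Calabi--Yau factors we take
limits of linear systems. The limiting volume form shows that these maps together
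are generically finite.

\section{Preliminaries}\label{sec:prelim}

\subsection{Degenerations}

Rational singularities are normal by definition, and log terminal singularities
are rational \cite[Theorem 5.22]{KM}. The results of \cite[Chapter 5]{KM} that we
use rest on vanishing theorems for projective resolutions, which hold for complex
spaces \cite{Nak87}.

\begin{definition}\label{def:deg}
A \emph{degeneration} is a proper flat morphism $\pi\colon\cX\to\Delta$ with
connected fibers of dimension $n\ge2$ such that $X_0$ has rational singularities,
$X_t$ is a manifold in $\cC$ for every $t\neq0$, and $X_t$ is K\"ahler for $t$ in
an open set $\Omega\subset\Delta^*$ with countable complement.
\end{definition}

The set $\Omega$ is connected, $\cX$ is normal and $X_0$ is irreducible. We
shrink $\Delta$ freely. A base change $t\mapsto t^k$ gives a degeneration with
the same central fiber. Put
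\[
\Sigma=\Sing X_0,\qquad U=\cX\setminus\Sigma,\qquad
U_0=X_0\setminus\Sigma,\qquad \cX^*=\cX\setminus X_0 .
\]
Then $\dim\Sigma\le n-2$, and $\pi$ is a submersion on the manifold $U$. We fix a
Hermitian form $\omega$ on $U$. A \emph{product chart} is a holomorphic
coordinate system $(z,t)$ around a point of $U_0$. Objects defined on fibers
$X_{t_j}$, with $t_j\to0$, are said to converge on $U_0$ if they converge in all
product charts.

The following theorem is needed only to pass from the setting of
Theorem~\ref{thm:main} to Definition~\ref{def:deg}.

\begin{theorem}[{\cite[Theorems 1 and 2]{LS2}}]\label{thm:LS}
Suppose that a proper holomorphic submersion with connected base and fibers has
a K\"ahler fiber with $c_1=0$. Then all fibers are in $\cC$, and the K\"ahler
locus is open and dense. Over a curve its complement is countable. If the given
fiber is irreducible hyperk\"ahler, every fiber is bimeromorphic to an
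irreducible hyperk\"ahler manifold.
\end{theorem}

\subsection{Beauville--Bogomolov products}

A \emph{Beauville--Bogomolov product} is a manifold
\[
Z_0\times Z_1\times\dots\times Z_r\times C,
\]
where $Z_0$ is a complex torus, $Z_1,\dots,Z_r$ are irreducible hyperk\"ahler
manifolds, and $C$ is a product of strict Calabi--Yau manifolds of dimension at
least three. Thus $C$ is simply connected and projective, with trivial canonical
bundle and $h^{2,0}(C)=0$. We allow $r=0$, and $Z_0$ or $C$ may be a point.

Every compact K\"ahler manifold with $c_1=0$ has a finite \'etale cover of this
form, and its canonical bundle is torsion \cite{Bea83}. A connected finite
\'etale cover of such a product is again one.

\begin{theorem}[{\cite[Lemmas 4.1--4.3 and proof of Theorem 4.4]{Li1}}]\label{thm:BB}
Consider a smooth family of compact K\"ahler manifolds with $c_1=0$ over a
connected curve. If one fiber is a Beauville--Bogomolov product, then locally on
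the base the family is a fiber product of families of factors of the same types.
The factors are unique up to permutation.
\end{theorem}

\subsection{Periods of hyperk\"ahler manifolds}

Let $Z$ be irreducible hyperk\"ahler of dimension $2m$, with Beauville--Bogomolov
form $q$. By Fujiki's relation \cite{Fuj87}, there is $c>0$ such that
\begin{equation}\label{eq:fujiki}
\int_Zu^mw^m=c\,q(u,w)^m\qquad\text{for }u,w\in H^2(Z,\C)\text{ with }q(u)=0 .
\end{equation}
The period domain is $\mathcal D=\{[u]:q(u)=0,\ q(u,\bar u)>0\}$. Call a period
\emph{generic} if it is orthogonal to no nonzero integral class. Generic periods
are dense in $\mathcal D$.

\begin{theorem}[{\cite{Ver13,Huy12}}]\label{thm:torelli}
On each connected component of the moduli space of marked irreducible
hyperk\"ahler manifolds, the period map is a surjective local biholomorphism onto
$\mathcal D$, and a generic period has exactly one preimage.
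\end{theorem}

\section{Extension of cohomology classes and local masses}\label{sec:mass}

Throughout this section $\pi$ is a degeneration. No assumption is made on $c_1$.

\subsection{Topology in degrees one and two}

\begin{lemma}\label{lem:H1}
The restriction $H^1(\cX,\Q)\to H^1(U_0,\Q)$ is surjective.
\end{lemma}

\begin{proof}
For small $\Delta$ we have $H^1(\cX,\Q)=H^1(X_0,\Q)$. Let
$\mu\colon\widetilde X\to X_0$ be a projective resolution which is an isomorphism
over $U_0$, with $\mu^{-1}(\Sigma)=\bigcup E_i$ a divisor. The exponential
sequence embeds $R^1\mu_*\Z$ in $R^1\mu_*\cO=0$, so
$H^1(X_0,\Q)=H^1(\widetilde X,\Q)$. In the exact sequence
\[
H^1(\widetilde X,\Q)\longrightarrow H^1(U_0,\Q)\longrightarrow
\bigoplus_i\Q[E_i]\longrightarrow H^2(\widetilde X,\Q),
\]
the last map is injective by the negativity lemma \cite[Lemma 3.39]{KM}.
\end{proof}

\begin{proposition}\label{prop:monodromy}
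The monodromy has finite order on $H^1(X_t,\Q)$ and $H^2(X_t,\Q)$.
\end{proposition}

\begin{proof}
Since $\cX^*$ is smooth, the shifted complex of nearby cycles $P=R\psi\,\Q[n]$ is
a perverse sheaf on $X_0$ \cite[\S10.3]{KS}. It carries the monodromy
automorphism $T$, which is the identity over $U_0$, and
$H^p(X_t,\Q)=\mathbb H^{p-n}(X_0,P)$.

Outside an analytic subset $\Sigma'\subset\Sigma$ of dimension at most $n-3$, the
set $\Sigma$ is a finite union of strata of dimension $n-2$ along which $(P,T)$
is locally the product of the stratum with a general normal slice. The slice is a
smoothing of a rational surface singularity. Let $F$ be its Milnor fiber. The
intersection form on $H_2(F)$ has $2p_g=0$ nonnegative eigenvalues
\cite[Theorem 2.24]{Ste83}, so it is negative definite. Hence
$H^2_c(F,\Q)\to H^2(F,\Q)$ is an isomorphism, and $T$ has finite order on
$H^2(F,\Q)$. Let $k$ be a common multiple of these orders, and let $I$ be the
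image of $T^k-1$ in the abelian category of perverse sheaves.

On a slice, $I$ is a vector space $I_x$ placed at the singular point $x$. Being
both a quotient and a subobject of $P$, it fits into maps
\[
H^2(F,\Q)\twoheadrightarrow I_x\hookrightarrow H^2_c(F,\Q)\cong H^2(F,\Q),
\]
whose composite is $T^k-1=0$. Thus $I_x=0$, and $I$ is supported on $\Sigma'$.
A perverse sheaf supported in dimension at most $n-3$ has no hypercohomology in
degrees below $3-n$. The action of $T^k-1$ on $H^p(X_t,\Q)$ factors through
$\mathbb H^{p-n}(X_0,I)$, so it vanishes for $p\le2$.
\end{proof}

For the rest of the section we make a base change so that these monodromies are
trivial. We write $H^p=H^p(X_t,\C)$ for $p=1,2$ and $t\ne0$. Fix a projective
resolution $\rho\colon\cW\to\cX$ which is an isomorphism over $U$.

\begin{lemma}\label{lem:extend}
For $p=1,2$, the restriction $H^p(\cW,\Q)\to H^p(X_t,\Q)$ is surjective.
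\end{lemma}

\begin{proof}
By the Wang sequence, a class on $X_t$ extends to $\cX^*=U\setminus U_0$. Its
residue in $H^{p-1}(U_0,\Q)$ is the restriction of a class $\gamma$ on $\cX$.
This is clear for $p=1$, and is Lemma~\ref{lem:H1} for $p=2$. Subtracting
$[dt/2\pi it]\cup\gamma$ removes the residue and does not change the restriction
to $X_t$. By the Gysin sequence, the corrected class extends to $U$.

Since $\Sigma$ has codimension at least three in $\cX$, the group $H^p(U,\Q)$
equals the intersection cohomology $I\!H^p(\cX,\Q)$ for $p\le2$. By the
decomposition theorem \cite{Sai88}, the intersection complex is a direct summand
of $R\rho_*\Q$. Therefore $H^p(\cW,\Q)\to H^p(U,\Q)$ is surjective.
\end{proof}

Choose closed real forms on $\cW$ restricting to a basis of $H^p$. Their
$(0,p)$-parts define a morphism of coherent sheaves
\begin{equation}\label{eq:F1}
H^p\otimes\cO_\Delta\longrightarrow R^p(\pi\rho)_*\cO_{\cW}/\text{torsion}.
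\end{equation}
Its image is torsion free, so its kernel $F^1H^p$ is a holomorphic subbundle over
the whole disc. The fibers over $\Delta^*$ satisfy the Hodge decomposition. Hence
base change holds there, and $F^1H^p$ extends the usual Hodge subbundle.

\subsection{Compactness of potentials}

The next lemma takes over the role of Gauduchon metrics. It rests on the
pseudoconcavity of $U_0$ in the sense of Andreotti \cite{And63}. Fix a small ball
$B_0$ in the $z$-variables of one product chart.

\begin{lemma}\label{lem:compact}
Let $t_j\to0$, and let $\varphi_j$ be quasi-plurisubharmonic functions on
$X_{t_j}$ with mean zero on $B_0$. Suppose that for each compact $K\subset U$
there is a constant $C_K$ with $dd^c\varphi_j\ge-C_K\omega$ on $K\cap X_{t_j}$.
Then the $\varphi_j$ are locally uniformly bounded above, and a subsequence
converges in $L^1_{\mathrm{loc}}$ on $U_0$.
\end{lemma}

\begin{proof}
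Let $K_0\subset U_0$ be a connected compact set containing $B_0$. We first
construct a domain $D$ with $K_0\subset D\Subset U_0$ such that every point of
$\partial D$ is the center of a small analytic disc whose boundary lies in $D$.
If $\Sigma$ is empty, take $D=X_0$.

Otherwise, since $\dim\Sigma\le n-2$, the set $\Sigma$ has arbitrarily small
strongly $(n-1)$-complete neighborhoods in $X_0$ \cite[Theorems 1 and 2]{Dem90}.
Choose one disjoint from $K_0$. It has a smooth exhaustion $\chi$ whose Levi form
has at least two positive eigenvalues at each regular point. Let
$c>\max_\Sigma\chi$ be a regular value, and let $D$ be the component of
$X_0\setminus\{\chi\le c\}$ containing $K_0$. At any point of $\partial D$, the
Levi form is positive on some complex tangent vector. The Levi polynomial then
gives a disc centered at that point on which $\chi>c$ away from the center.

Transport $D$ to domains $D_t\subset X_t$ by a smooth trivialization near
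$\overline D$. Let $M_j$ be the maximum of $\varphi_j$ on $\overline D_{t_j}$,
attained at $x_j$. We may assume that $x_j\to x\in\overline D$. If
$x\in\partial D$, translate the disc at $x$, in a product chart, so that its
center is $x_j$. By the submean inequality, $\varphi_j\ge M_j-C$ somewhere on its
boundary circle, and these circles converge to a compact subset of $D$.

Thus, whether or not $x\in\partial D$, the nonpositive functions $\varphi_j-M_j$
do not tend to $-\infty$ locally uniformly on $D$. Since $D$ is connected, the
compactness theorem for plurisubharmonic functions gives a subsequence converging
in $L^1_{\mathrm{loc}}(D)$. The normalization on $B_0$ then bounds $M_j$. This
applies to every subsequence, and exhausting $U_0$ by sets $K_0$ finishes the
proof.
\end{proof}

We also note that every plurisubharmonic function on $U_0$ is constant. Indeed,
it extends across the codimension two subset $\Sigma$ of the compact normal space
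$X_0$ \cite{GR56}.

\subsection{The local mass of a pseudoeffective class}

\begin{proposition}\label{prop:mass}
Let $\beta\colon\Delta\to H^2$ be a smooth family of real classes which are
pseudoeffective of type $(1,1)$ on a dense subset of $\Delta^*$. Then for $t\ne0$
the class $\beta(t)$ contains a closed real $(1,1)$-form $\theta_t$ such that the
$\theta_t$ and their fiberwise derivatives are bounded on compact subsets of $U$.
Moreover, for each compact $K\subset U$ there is a constant $C_K$ such that
\begin{equation}\label{eq:mass}
\int_{K\cap X_t}S\wedge\omega^{n-1}\le C_K
\end{equation}
for all small $t\ne0$ and all closed positive $(1,1)$-currents $S\in\beta(t)$.
\end{proposition}

\begin{proof}
\emph{Step 1: representatives with a pole.} This step follows
\cite[Proposition 3.3]{Li1}. By continuity, $\beta$ is a section of $F^1H^2$.
Write $\beta=\sum\alpha_ae_a$ in a holomorphic frame, with smooth coefficients
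$\alpha_a$. Let $\eta_a$ be the combination of our closed forms on $\cW$ that
corresponds to $e_a$; its coefficients are holomorphic in $t$. By \eqref{eq:F1},
the class of $\eta_a^{0,2}$ is torsion supported at $0$. As $\Delta$ is Stein,
there are an integer $N\ge0$ and smooth $(0,1)$-forms $b_a$ on $\cW$ with
$\dbar b_a=t^N\eta_a^{0,2}$.

Put $\zeta_t=\sum\alpha_a\eta_a|_{X_t}$ and $b_t=\sum\alpha_ab_a|_{X_t}$. Then
\[
\theta_t=\zeta_t-2\operatorname{Re}d(t^{-N}b_t)
=\zeta_t^{1,1}-2\operatorname{Re}(t^{-N}\Psi_t),\qquad \Psi_t=\partial b_t,
\]
is a closed real $(1,1)$-form in $\beta(t)$. Both $\zeta_t^{1,1}$ and $\Psi_t$
are smooth relative forms on $U$. We may subtract from $\Psi_t$ the fiberwise
$dd^c$ of any smooth complex function on $U$ without changing the class of
$\theta_t$.

\emph{Step 2: removal of the pole.} We show that such changes make $\Psi$ vanish
to order $N$ along $U_0$. Suppose that it vanishes to order $k$, where
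$0\le k<N$. Then
\[
\Psi_t=\sum_{p+q=k}t^p\bar t^{\,q}\,\Psi_{pq}+O(|t|^{k+1})
\]
locally uniformly, with smooth $(1,1)$-forms $\Psi_{pq}$ on $U_0$.

Given $\vartheta\in\R$, choose $t_j\to0$ with $t_j/|t_j|\to e^{i\vartheta}$ and
$\beta(t_j)$ pseudoeffective. The forms $|t_j|^{N-k}\theta_{t_j}$ converge on
$U_0$ to
\[
\Theta(\vartheta)=-2\operatorname{Re}\sum_{p+q=k}e^{i(p-q-N)\vartheta}\,\Psi_{pq}.
\]
By the $\partial\dbar$-lemma there are functions $\varphi_j$ with
$|t_j|^{N-k}\theta_{t_j}+dd^c\varphi_j\ge0$. Lemma~\ref{lem:compact} gives a
function $\varphi_\vartheta$ on $U_0$ with
\[
S_\vartheta:=\Theta(\vartheta)+dd^c\varphi_\vartheta\ge0 .
\]

The frequencies $p-q-N$ are distinct integers in $[1-2N,-1]$. So for the angles
$\vartheta_l=\vartheta+\pi l/N$, $0\le l<2N$, we have
$\sum_l\Theta(\vartheta_l)=0$. Consequently $\sum_l\varphi_{\vartheta_l}$ is
plurisubharmonic on $U_0$, hence constant. The positive currents
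$S_{\vartheta_l}$ thus add up to zero, and each of them vanishes. It follows that
$\Theta(\vartheta)=-dd^c\varphi_\vartheta$, and $\varphi_\vartheta$ is smooth by
elliptic regularity.

The characters $e^{\pm i(p-q-N)\vartheta}$ are linearly independent, so each
$\Psi_{pq}$ is a complex linear combination of finitely many forms
$\Theta(\vartheta)$. Hence $\Psi_{pq}=dd^cu_{pq}$ for a smooth function $u_{pq}$
on $U_0$. Extend $u_{pq}$ smoothly to $U$ and subtract the fiberwise $dd^c$ of
$\sum t^p\bar t^{\,q}u_{pq}$. The new $\Psi$ vanishes to order $k+1$. Induction
and Taylor's formula prove the first assertion.

\emph{Step 3: the mass.} Let $t_j\to0$, and let
$S_j=\theta_{t_j}+dd^c\varphi_j$ be positive currents. By
Lemma~\ref{lem:compact}, the normalized $\varphi_j$ are bounded in
$L^1_{\mathrm{loc}}$. Pairing $S_j$ with a cutoff function times $\omega^{n-1}$
and integrating by parts bounds its mass on $K$. Since the sequence was
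arbitrary, \eqref{eq:mass} follows.
\end{proof}

\subsection{Limits of linear systems}

\begin{proposition}\label{prop:linear}
Let $\ell\in H^2$ be an integral class which is pseudoeffective of type $(1,1)$
on a dense subset of $\Delta^*$. Let $t_j\to0$, and let $L_j$ be line bundles on
$X_{t_j}$ of class $\ell$. Suppose that $N_k=h^0(L_j^k)$ is independent of $j$
and that $N_k\ge ck^d$ for large $k$, with $c>0$. Then, after passing to a
subsequence, there are an integer $k$ and bases of $H^0(L_j^k)$ with the
following property. The associated maps $g_j$ converge, outside a proper analytic
subset of $U_0$, to a meromorphic map $g\colon U_0\dashrightarrow\PP^{N_k-1}$ of
generic rank at least $d$.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:mass} to the constant class $\ell$, and give $L_j$ a
metric with curvature form $\theta_{t_j}$. On small product charts, choose
holomorphic frames of $L_j$ whose weights are bounded independently of $j$. The
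transition functions and their inverses are bounded. Along a subsequence they
converge to the transition functions of a line bundle $L_0$ on $U_0$.

For a nonzero $s\in H^0(L_j^k)$, the function $k^{-1}\log|s|^2$ is
$\theta_{t_j}$-plurisubharmonic. By Lemma~\ref{lem:compact} and Jensen's
inequality, sections of $L^2$-norm one on $B_0$ are locally uniformly bounded.
After a diagonal extraction, orthonormal bases for this norm converge for every
$k$. Their limits span spaces $R_k\subset H^0(U_0,L_0^k)$ of dimension $N_k$, and
$R_kR_l\subset R_{k+l}$. By \eqref{eq:mass}, the divisor of a nonzero element of
$R_k$ has mass at most $Ck$ on $B_0$. Its multiplicities on a smaller ball $B_0'$
are therefore at most $C'k$, with $C'$ independent of $k$.

We conclude with Siegel's counting argument. Let $e$ be the largest generic rank
of the maps defined by the $R_k$, attained by the map $g$ of $R_{k_0}$. Choose
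$x\in B_0'$ and $s_0\in R_{k_0}$ such that $s_0(x)\ne0$ and $g$ has rank $e$ at
$x$. For $k=lk_0$, the space $R_k$ contains $s_0^{l-1}R_{k_0}$. By maximality of
$e$, the functions $s/s_0^l$ with $s\in R_k$ are constant on the fibers of $g$
near $x$. They are thus functions of $e$ variables, and the nonzero ones vanish
to order at most $C'k$ at $x$. Hence $N_k\le(C'k+1)^e$, which forces $e\ge d$.
\end{proof}

\section{The Beauville--Bogomolov product over the punctured disc}\label{sec:product}

From now on $\pi$ is a degeneration with $c_1(X_t)=0$ for $t\ne0$.

\subsection{The canonical sheaf of the total space}

\begin{lemma}\label{lem:canonical}
We have $NK_{\cX}\sim0$ for some $N\ge1$. If $X_0$ is log terminal, the pair
$(\cX,X_0)$ is purely log terminal. If $K_{X_t}$ is trivial for $t\ne0$, then one
can take $N=1$, and $X_0$ is automatically log terminal.
\end{lemma}

\begin{proof}
For some $N$, the bundle $K_{X_t}^N$ is trivial for uncountably many
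$t\in\Omega$. Semicontinuity gives sections of both $K_{X_t}^N$ and
$K_{X_t}^{-N}$ for every $t\ne0$, so all these bundles are trivial.

The direct image of the reflexive sheaf $\omega_{\cX}^{[N]}$ is coherent and
torsion free of rank one. Let $\eta$ generate it. Then $\eta$ has no zeros on
$\cX^*$. It cannot vanish along $U_0$, since $\eta/t$ would then be a section
too. As $U_0$ is irreducible, $\eta$ has no zeros on $U$, and $NK_{\cX}\sim0$.

The second assertion is inversion of adjunction \cite[Theorem 5.50]{KM}. If
$N=1$, then $K_{X_0}\sim0$ by adjunction on $U_0$, and rational Gorenstein
singularities are canonical \cite[Corollary 5.24]{KM}.
\end{proof}

\subsection{The product cover}

\begin{proposition}\label{prop:cover}
Suppose that $X_0$ is log terminal. After a finite base change there is a finite
surjective morphism $\cX'\to\cX$ such that $\cX'\to\Delta$ is a degeneration
whose fibers over $\Omega$ are Beauville--Bogomolov products.
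\end{proposition}

\begin{proof}
Choose a holomorphic section of $\pi$ through a point of $U_0$, and a parameter
$t^*\in\Omega$. The section identifies $\pi_1(\cX^*)$ with $G\rtimes\Z$, where
$G=\pi_1(X_{t^*})$ and the generator of $\Z$ is a meridian of $U_0$. Since $G$ is
finitely generated, it has a characteristic subgroup $G'$ of finite index which
defines a Beauville--Bogomolov cover of $X_{t^*}$.

After a base change, $\Z$ acts trivially on $G/G'$. The map $G\to G/G'$ then
extends to a homomorphism on $\pi_1(\cX^*)$ which kills the meridian, and so
factors through $\pi_1(U)$. We obtain a finite \'etale cover of $U$ with connected
fibers over $\Delta^*$. It extends to a finite cover $\cX'\to\cX$ with $\cX'$
normal \cite[Theorem 3.4]{DG94}.

The cover is \'etale in codimension one. By Lemma~\ref{lem:canonical} and
\cite[Proposition 5.20]{KM}, the pair $(\cX',X_0')$ is purely log terminal. Hence
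$X_0'$ is normal and log terminal \cite[Theorem 5.50 and Proposition 5.51]{KM}.
It is connected, being a limit of connected fibers. Thus $\cX'\to\Delta$ is a
degeneration, and Theorem~\ref{thm:BB} applies over $\Omega$.
\end{proof}

\section{Extension of the periods}\label{sec:periods}

In this section and the next we assume that the monodromy on $H^1$ and $H^2$ is
trivial and that
\begin{equation}\label{eq:product}
X_t=Z_{0,t}\times Z_{1,t}\times\dots\times Z_{r,t}\times C_t\qquad(t\in\Omega)
\end{equation}
is a Beauville--Bogomolov product. The factors give distinct summands of $H^2$,
so their labels are well defined on $\Omega$. We write $V_i\subset H^2$ for the
summand of $Z_{i,t}$ and put $d=\dim C_t$. Forms on a factor are identified with
their pullbacks to $X_t$.

\subsection{The relative volume form}

By the proof of Lemma~\ref{lem:canonical}, $K_{\cX}\sim0$ and $(\cX,X_0)$ is
purely log terminal. Write a generator of $\omega_{\cX}$ as $dt\wedge\tau$, where
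$\tau$ is a nowhere vanishing relative $n$-form on $U$.

\begin{lemma}\label{lem:volume}
As $t\to0$, the integral $\int_{X_t}|\tau_t|^2$ stays between two positive
constants. On a slit disc, the periods of $\tau_t$ are $O(|t|^{-\varepsilon})$
for every $\varepsilon>0$.
\end{lemma}

\begin{proof}
The lower bound comes from any one product chart. For the upper bound, choose
the resolution $\cW$ so that its central fiber has simple normal crossing
support. The discrepancies of $(\cX,X_0)$ are integers greater than $-1$. So the
only pole of $(dt/t)\wedge\tau$ on $\cW$ is a simple pole along the strict
transform of $X_0$.

Near a point of the central fiber we can therefore choose coordinates with
\[
t=z_0^{a_0}\cdots z_n^{a_n},\quad a_0\ge1,\qquad
\frac{dt}t\wedge\tau=\phi\,\frac{dz_0}{z_0}\wedge dz_1\wedge\dots\wedge dz_n,
\]
where $\phi$ is holomorphic. Then
$\tau_t=a_0^{-1}\phi\,dz_1\wedge\dots\wedge dz_n$, and $(z_1,\dots,z_n)$ is at
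most $a_0$-to-one on $X_t$. Finitely many such charts give the upper bound.

In particular $\tau$ is a relative logarithmic $n$-form on $\cW$. For any proper
map with normal crossing central fiber, the relative logarithmic de Rham
cohomology is a vector bundle with a logarithmic connection whose residue has
eigenvalues in $[0,1)$ \cite[Theorem 2.18 and Proposition 2.20]{Ste76}. The
periods of a holomorphic section are therefore bounded by a power of
$\log(1/|t|)$.
\end{proof}

\subsection{Nondegeneracy of the limiting periods}

Let $v_0(t)$ be a holomorphic frame of $\det F^1H^1$ over $\Delta$. For
$t\in\Omega$ it is the class of a holomorphic volume form of the torus $Z_{0,t}$.

For $i\ge1$, the intersection $F^1H^2\cap(V_i\otimes\cO_\Delta)$ is saturated in
$V_i\otimes\cO_\Delta$, so it is a subbundle of corank one. Let $u_i(t)$ be a
holomorphic frame of its orthogonal line for the Beauville--Bogomolov form $q_i$.
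For $t\in\Omega$ it spans $H^{2,0}(Z_{i,t})$. Put $v_i=u_i^{m_i}$, where
$2m_i=\dim Z_{i,t}$. By \eqref{eq:fujiki} and the nondegeneracy of $q_i$, we have
$v_i(0)\ne0$. Define
\[
h_i(t)=\Bigl|\int_{Z_i}v_i(t)\,\overline{v_i(t)}\Bigr|\qquad(0\le i\le r),
\]
using the fixed cohomology ring of the factor. These are Lipschitz functions near
$0$.

\begin{proposition}\label{prop:periods}
We have $h_i(0)>0$ for all $i$. Consequently $F^1H^1$ is transversal to its
conjugate at $t=0$, and $[u_i(0)]$ lies in the period domain for $i\ge1$.
\end{proposition}

\begin{proof}
Trivialize the cohomology of the fibers over a slit disc. The K\"unneth
decomposition is constant on the connected part of the slit disc lying in
$\Omega$. There we can write
\[
[\tau_t]=v_0(t)\otimes\dots\otimes v_r(t)\otimes v_C(t),\qquad
v_C(t)\in H^d(C_t,\C).
\]
Fix Euclidean norms on the cohomology groups. The $|v_i(t)|$ are bounded below,
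so $|v_C(t)|=O(|t|^{-\varepsilon})$ by Lemma~\ref{lem:volume}. The same lemma gives
\[
c\le\int_{X_t}|\tau_t|^2\le C\,|v_C(t)|^2\prod_ih_i(t)
\le C_\varepsilon|t|^{-2\varepsilon}\prod_ih_i(t).
\]
If some $h_i(0)$ vanished, the product would be $O(|t|)$, a contradiction for
$\varepsilon<1/2$.

The condition $h_0(0)\ne0$ is the asserted transversality. For $i\ge1$, formula
\eqref{eq:fujiki} gives $q_i(u_i(0),\overline{u_i(0)})\ne0$, and this number is a
limit of positive ones.
\end{proof}

For $t\in\Omega$, let $\tau_{i,t}$ be the holomorphic volume form of $Z_{i,t}$
with class $v_i(t)$. Define a volume form $\tau_{C,t}$ on $C_t$ by
\begin{equation}\label{eq:wedge}
\tau_t=\tau_{0,t}\wedge\dots\wedge\tau_{r,t}\wedge\tau_{C,t}.
\end{equation}
By Fubini's theorem, Lemma~\ref{lem:volume} and Proposition~\ref{prop:periods},
\begin{equation}\label{eq:tauC}
\int_{C_t}|\tau_{C,t}|^2=O(1)\qquad(t\to0).
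\end{equation}

\section{Limits of the factor projections}\label{sec:limits}

\subsection{Meromorphic limits and their extension}

We need the local form of the compactness theorem of \cite[Proposition 3.3]{LS1}
and \cite[Lemma 6.5]{Li1}.

\begin{lemma}\label{lem:energy}
Let $(Y_j,\kappa_j)$ be compact K\"ahler manifolds converging smoothly to a compact
K\"ahler manifold $(Y,\kappa)$. Let $f_j\colon P\to Y_j$ be holomorphic maps from
a polydisc such that the forms $f_j^*\kappa_j$ have locally bounded mass. Then a
subsequence converges smoothly, on compact sets outside a proper analytic subset,
to a meromorphic map $P\dashrightarrow Y$.
\end{lemma}

\begin{proof}
The proof of \cite[Lemma 6.5]{Li1} takes place in coordinate polydiscs and
applies unchanged. We recall its steps. A subsequence of $f_j^*\kappa_j$ converges
to a closed positive current $S$. For $\delta>0$ the set
$A=\{x:\nu(S,x)\ge\delta\}$ is a proper analytic subset \cite{Siu74}. If $\delta$
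is small, the small energy estimate for harmonic maps gives local gradient bounds
off $A$, and hence a holomorphic limit $f$ of locally finite energy. By Fubini's
theorem and removal of singularities, $f$ extends holomorphically to almost every
coordinate disc in each direction. Shiffman's theorem \cite[Theorem 1]{Shi94}
then shows that $f$ is meromorphic.
\end{proof}

\begin{lemma}\label{lem:hartogs}
A meromorphic map $f$ from $U_0$ to a compact K\"ahler manifold $Y$ extends
meromorphically to $X_0$.
\end{lemma}

\begin{proof}
A point of $\Sigma$ has a connected neighborhood $V$ with a finite map
$p\colon V\to P$, of degree $e$ say, onto a polydisc in $\C^n$. Sending $z$ to
the cycle $\sum_{p(x)=z}f(x)$ gives a meromorphic map
$F\colon P\setminus p(\Sigma\cap V)\dashrightarrow\Sym^eY$. The smallest analytic
subset containing its image is in $\cC$, so we may regard $F$ as a meromorphic map
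to a compact K\"ahler manifold. By Siu's theorem \cite{Siu75}, it extends across
the codimension two set $p(\Sigma\cap V)$.

Consider the pairs $(x,y)\in V\times Y$ such that $y$ belongs to a cycle in
$F(p(x))$. They form an analytic set of dimension $n$, and the closure of the
graph of $f$ is one of its irreducible components.
\end{proof}

\subsection{The Calabi--Yau factors}

Since $h^{2,0}(C_t)=0$, the K\"ahler cone of $C_t$ is independent of $t$ outside a
countable subset of $\Omega$ \cite[Theorem 0.9]{DP04}. Choose an integral class
$\ell$ in this cone, and a sequence $t_j\to0$ in $\Omega$ along which $\ell$ is
ample. We pass to subsequences of $(t_j)$ without comment.

\begin{proposition}\label{prop:CY}
The forms $\tau_{C,t_j}$ converge on $U_0$ to a holomorphic $d$-form $\tau_{C,0}$.
If $\tau_{C,0}\ne0$, there is a meromorphic map $g$ from $U_0$ to a projective
space with $\ker dg=\ker\tau_{C,0}$ at a general point.
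\end{proposition}

Here the kernel of a form is the kernel of contraction with it.

\begin{proof}
If $d=0$, this follows from \eqref{eq:tauC}. Otherwise let $\kappa_j\in\ell$ be the
Ricci-flat K\"ahler form on $C_{t_j}$ given by Yau's theorem \cite{Yau78}. Then
$i^{d^2}\tau_{C,t_j}\wedge\overline{\tau_{C,t_j}}=c_j\kappa_j^d$, and the constants
$c_j$ are bounded by \eqref{eq:tauC}. Pulling back to $X_{t_j}$, we get
\[
|\tau_{C,t_j}|_\omega^{2/d}\le C\,\tr_\omega\kappa_j .
\]
By Proposition~\ref{prop:mass}, the right side is locally bounded in $L^1$. The
submean inequality bounds the holomorphic coefficients of $\tau_{C,t_j}$ locally
uniformly, so a subsequence converges.

Let $L_j$ be the pullback to $X_{t_j}$ of an ample line bundle of class $\ell$ on
$C_{t_j}$. By Kodaira vanishing and Riemann--Roch, $h^0(L_j^k)$ is a polynomial
of degree $d$ in $k$, independent of $j$. Take $g_j\to g$ as in
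Proposition~\ref{prop:linear}. Each $g_j$ factors through $C_{t_j}$, so
$\ker\tau_{C,t_j}\subset\ker dg_j$.

Wherever $\tau_{C,0}$ is nonzero it is decomposable, being a limit of
decomposable forms. Its kernel then has dimension $n-d$ and is the limit of the
kernels of the $\tau_{C,t_j}$. Thus $\ker\tau_{C,0}\subset\ker dg$ at a general
point. Equality holds because $g$ has rank at least $d$.
\end{proof}

\subsection{The torus and the hyperk\"ahler factors}

\begin{proposition}\label{prop:factors}
For $0\le i\le r$ there are a compact K\"ahler manifold $Y_i$, a holomorphic volume
form $\tau_{Y_i}$ on it, and a meromorphic map $f_i\colon U_0\dashrightarrow Y_i$
such that $\tau_{i,t_j}\to f_i^*\tau_{Y_i}$ outside a proper analytic subset of
$U_0$. The manifold $Y_0$ is a torus. For $i\ge1$, the manifold $Y_i$ is
irreducible hyperk\"ahler and deformation equivalent to $Z_{i,t}$.
\end{proposition}

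\begin{proof}
\emph{Step 1: the torus.} By Proposition~\ref{prop:periods}, the quotients
\[
A_t=(F^1H^1)_t^*\big/H_1(Z_0,\Z)
\]
form a smooth family of complex tori near $t=0$. Put $Y_0=A_0$, and choose
K\"ahler forms on $A_t$ depending smoothly on $t$. For $t\in\Omega$, their
pullbacks by the Albanese maps $X_t\to A_t$ are semipositive, and their classes
extend smoothly over $t=0$. Proposition~\ref{prop:mass} and
Lemma~\ref{lem:energy} give a meromorphic limit $f_0$ of the Albanese maps. The
form $\tau_{0,t}$ is the pullback of the volume form of class $v_0(t)$ on $A_t$,
which proves the claim for $i=0$.

\emph{Step 2: comparison of a hyperk\"ahler factor with a fixed family.} Fix
$i\ge1$, and write $Z_t=Z_{i,t}$, $u=u_i$ and $m=m_i$. The marked manifolds $Z_t$,
$t\in\Omega$, lie in one component of the moduli space. By
Proposition~\ref{prop:periods} and Theorem~\ref{thm:torelli}, this component
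contains a marked manifold $Y_i$ with period $[u(0)]$.

Parametrize the small deformations $Y^p$ of $Y_i$ by their periods $p$. Choose
K\"ahler forms $\kappa^p$ and symplectic forms $\sigma^p$ on them, depending
smoothly and holomorphically on $p$ respectively. Near $0$ we have
$u(t)=\lambda(t)[\sigma^{[u(t)]}]$ with $\lambda$ a holomorphic unit. Put
\[
\beta(t)=[\kappa^{[u(t)]}]\in V_i,\qquad
\tau_{Y_i}=\bigl(\lambda(0)\,\sigma^{[u(0)]}\bigr)^m .
\]
The class $\beta(t)$ is smooth across $t=0$.

Fix a small $t\in\Omega$, and let generic periods $p$ tend to $[u(t)]$. Let $Z^p$
be the small deformation of $Z_t$ with period $p$. Theorem~\ref{thm:torelli} gives
marked isomorphisms $\phi^p\colon Z^p\to Y^p$. The classes of the K\"ahler forms
$(\phi^p)^*\kappa^p$ tend to $\beta(t)$. Their masses with respect to a smooth
family of K\"ahler metrics on the $Z^p$ are therefore bounded. A subsequence
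converges to a closed positive $(1,1)$-current on $Z_t$ in the class $\beta(t)$.

In particular $\beta(t)$ is pseudoeffective on $X_t$ for all small $t\in\Omega$.
So the pullbacks of these limit currents satisfy \eqref{eq:mass}, with constants
independent of $t$. Moreover $(\lambda(t)(\phi^p)^*\sigma^p)^m$ converges smoothly
to $\tau_{i,t}$, since a holomorphic two-form on $Z^p$ is determined by its class.

\emph{Step 3: passage to the limit.} Cover $U_0$ by countably many relatively
compact product charts. For $t=t_j$, choose $p_j$ from the sequence in Step~2. Let
$X_j'$ be the product \eqref{eq:product} with $Z_{t_j}$ replaced by $Z^{p_j}$,
regarded as another complex structure on $X_{t_j}$. Let
$F_j\colon X_j'\to Y^{p_j}$ be the projection followed by $\phi^{p_j}$.

Taking $p_j$ close enough to $[u(t_j)]$, we arrange that $p_j\to[u(0)]$ and that
the following hold on those of the first $j$ charts which are defined at $t_j$:
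\begin{enumerate}
\item $X_j'$ has holomorphic coordinates within $1/j$ of the given ones in $C^j$;
\item the mass of $F_j^*\kappa^{p_j}$ exceeds that of the limit current, on the
closure of the chart, by at most one;
\item $(\lambda(t_j)F_j^*\sigma^{p_j})^m$ is uniformly within $1/j$ of
$\tau_{i,t_j}$.
\end{enumerate}
By (2) and \eqref{eq:mass}, Lemma~\ref{lem:energy} applies to $F_j$ in the
coordinates of (1). A diagonal subsequence converges in all charts, and the limits
glue to a meromorphic map $f_i\colon U_0\dashrightarrow Y_i$. By (3), we have
$\tau_{i,t_j}\to f_i^*\tau_{Y_i}$.
\end{proof}

\section{Proof of the main theorems}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $X_0$ be the fiber in question. We may assume $n\ge2$. The smooth fibers lie
over a connected Zariski open subset of $B$, in which the K\"ahler locus is dense
by Theorem~\ref{thm:LS}. Choose a coordinate disc through $0$ which meets this
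locus. Its singular fibers form a discrete set. Applying Theorem~\ref{thm:LS} to
their complement and shrinking the disc, we obtain a degeneration with central
fiber $X_0$ and $c_1(X_t)=0$.

If $K_{X_b}$ is trivial, the same holds for nearby fibers, by constancy of
$h^{n,0}$. It then holds for all smooth fibers, by semicontinuity of
$h^0(\pm K)$. In this case Lemma~\ref{lem:canonical} shows that a fiber with
rational singularities is log terminal. So $X_0$ is log terminal in both cases of
the theorem.

Class $\cC$ is stable under finite images. By Propositions~\ref{prop:cover} and
\ref{prop:monodromy}, we may therefore assume that we are in the situation of
Section~\ref{sec:periods}. Take $f_0,\dots,f_r$ and $\tau_{C,0}$ from
Propositions~\ref{prop:factors} and \ref{prop:CY}. Passing to the limit in
\eqref{eq:wedge} gives
\begin{equation}\label{eq:limit}
\tau|_{U_0}=f_0^*\tau_{Y_0}\wedge\dots\wedge f_r^*\tau_{Y_r}\wedge\tau_{C,0}
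\end{equation}
outside a proper analytic subset. The left side has no zeros, so
$\tau_{C,0}\ne0$, and Proposition~\ref{prop:CY} provides the map $g$. By
Lemma~\ref{lem:hartogs} we obtain a meromorphic map
\[
\Phi=(f_0,\dots,f_r,g)\colon X_0\dashrightarrow
Y_0\times\dots\times Y_r\times\PP^M .
\]

Let $\xi$ be a tangent vector at a general point with $d\Phi(\xi)=0$. Contraction
with $\xi$ kills each factor on the right of \eqref{eq:limit}. It therefore kills
the volume form $\tau|_{U_0}$, and $\xi=0$. Thus $\Phi$ is generically finite onto
its image, which is a subvariety of a compact K\"ahler manifold. Hence
$X_0\in\cC$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hk}]
Reduce to a degeneration as above. By Theorem~\ref{thm:LS}, its K\"ahler fibers
are simply connected and have the same holomorphic forms as an irreducible
hyperk\"ahler manifold. Since they have $c_1=0$, they are themselves irreducible
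hyperk\"ahler. No cover is needed, and the preceding proof gives a generically
finite map $f_1\colon X_0\dashrightarrow Y_1$, with $Y_1$ deformation equivalent
to $X_b$.

Outside a proper analytic subset $A\subset U_0$, the map $f_1$ is the limit of
the maps $F_j$ in the proof of Proposition~\ref{prop:factors}. These maps are now
isomorphisms. Suppose that $f_1$ has degree at least two. Then almost every point
of $Y_1$ has two preimages in $U_0\setminus A$ at which $f_1$ is a local
biholomorphism. By smooth convergence, such a point has two preimages under $F_j$
for large $j$, which is impossible. Hence $f_1$ is bimeromorphic.
\end{proof}

\end{document}
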